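\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\rG}{\mathring{G}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Multifractality in the critical ultrametric ensemble]{Multifractal eigenvectors of the critical ultrametric ensemble: beyond the termination point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
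The ultrametric ensemble is a hierarchical random matrix model of the Anderson transition. At its critical point the eigenvectors are predicted to be multifractal. We prove this for every fixed, sufficiently small coupling $b$ as the size of the matrix tends to infinity, and we determine the exponents to leading order in $b$. The averaged inverse participation ratios decay with an exponent proportional to $\Gamma(q-\frac12)/\Gamma(q-1)$ for all $q>1$. A typical eigenvector has the same exponent only up to $q=\vartheta\approx2.4056$, after which its exponent is linear in $q$. The proof derives a kinetic-type equation for the law of the participation ratios and uses the representation of its solution as a random sum over a branching random walk.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be $\R$ or $\mathbb C$. A standard Gaussian variable $g\in\F$ is centered with $\E|g|^2=1$, and rotation invariant if $\F=\mathbb C$. The \emph{blocks of level $r\ge0$} are the sets $\{(k-1)2^r+1,\dots,k2^r\}$, $k\ge1$, and $B_r$ is the first of them. For $x\neq y$, let $d(x,y)$ be the largest $r$ such that $x$ and $y$ lie in different blocks of level $r$. Given a small $b>0$, put $\eps_r=b2^{-r}$ and consider the Hermitian array
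\[
H(x,x)=\omega_x,\qquad H(x,y)=\eps_{d(x,y)}\,g_{xy}\quad(x<y).
\]
All variables are independent, the $g_{xy}$ are standard Gaussian, and the $\omega_x$ have a common density $\rho$. The restriction $H_n$ of $H$ to $B_n$ is the \emph{critical ultrametric ensemble} of size $N=2^n$. It satisfies
\begin{equation}\label{eq:rec}
H_{r+1}=\begin{pmatrix}H_r&\eps_rV_r\\ \eps_rV_r^*&H_r'\end{pmatrix},
\end{equation}
where $H_r'$ is an independent copy of $H_r$ and $V_r$ has independent standard Gaussian entries. The eigenvalues $\lambda_\alpha$ of $H_n$ are almost surely simple. We study the unit eigenvectors $u_\alpha$ through the \emph{inverse participation ratios}
\[
I_q(u)=\sum_x|u(x)|^{2q},\qquad q>1 .
\]

\subsection{Motivation and related models}
For a localized vector $I_q$ is of order one, and for a uniformly spread vector it is of order $N^{1-q}$. At an Anderson transition one expects $I_q\approx N^{-(q-1)D_q}$ with a non-constant function $D_q\in(0,1)$. This is called \emph{multifractality}; see the review \cite{EM}.

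The usual test cases are matrices whose entries decay like the inverse of the distance. They include the power-law band matrices of \cite{MFDQS} and their hierarchical version above, which is due to Fyodorov, Ossipov and Rodriguez \cite{FOR}. Levitov \cite{Lev} proposed to describe such models at weak coupling by resonant pairs of eigenvectors appearing at successive scales. From this picture Mirlin and Evers \cite{ME} obtained a kinetic equation for the law of $I_q$. They predicted the exponents and found that the typical and the averaged exponents separate at $q\approx2.4056$, the \emph{termination} of the multifractal spectrum. The averaged exponents of the ultrametric ensemble were computed in \cite{FOR} by a virial expansion. These derivations are not rigorous.

\subsection{Earlier rigorous work, assumptions and results}
For ultrametric ensembles whose entries decay like $2^{-a\,d(x,y)}$, von Soosten and Warzel proved localization for $a>1$ and delocalization in part of the range $a<1$ \cite{vSW1,vSW2}. The critical case $a=1$ is not covered by these works. Eigenvectors that are neither localized nor ergodic are known in the Rosenzweig--Porter model \cite{vSW3}, where a single fractal dimension describes them. Multifractal scaling has been proved in other settings, for singular billiards \cite{KU} and for a sigma model on trees \cite{PW}. We know of no earlier proof for the critical ultrametric or power-law ensembles.

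We assume throughout:
\begin{itemize}
\item[\textbf{(A)}] $\rho$ is Lipschitz continuous and $\int(\rho')^2/\rho<\infty$.
\end{itemize}
Gaussian and Cauchy densities are allowed. Under (A), $\rho$ is bounded, and its Stieltjes transform is bounded on the upper half-plane.

Put $a_1(y)=1/(1+y^2)$ and $a_2(y)=1-a_1(y)$. For $q>1$ define
\begin{equation}\label{eq:T}
T(q)=\int_0^\infty(1-a_1^q-a_2^q)\frac{dy}{y^2}
=\int_0^\infty(1-a_1^{q-1})\frac{dy}{y^2}
=\sqrt\pi\,\frac{\Gamma(q-\frac12)}{\Gamma(q-1)} .
\end{equation}
The second equality follows by substituting $1/y$ for $y$ in the term $a_2^q$. The function $T$ is strictly concave, $T(1+)=0$, and $T(q)=o(q)$ at infinity. Hence $T(q)/q$ increases strictly up to its unique maximizer $\vartheta\approx2.4056$, where $T'(\vartheta)=T(\vartheta)/\vartheta$. Set
\[
\tau(q)=\begin{cases}T(q),&1<q\le\vartheta,\\ qT(\vartheta)/\vartheta,&q\ge\vartheta,\end{cases}
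\qquad\qquad \kappa(E)=2\,\E|g|\,\rho(E).
\]

\begin{theorem}[Typical eigenvectors]\label{thm:typ}
Let $q>1$ and $\delta>0$. For every sufficiently small $b>0$,
\[
\limsup_{n\to\infty}\ 2^{-n}\,\E\,\#\Big\{\alpha:\ \Big|\frac{\log I_q(u_\alpha)}{bn}+\kappa(\lambda_\alpha)\tau(q)\Big|>\delta\Big\}\le\delta .
\]
\end{theorem}

\begin{theorem}[Averaged moments]\label{thm:av}
Let $q>1$ and $\delta>0$. For every sufficiently small $b>0$ and every interval $J=[E_0,E_0+b)$, the sequence
\[
\ell_n=\frac1{bn}\log\Big(2^{-n}\,\E\sum_{\lambda_\alpha\in J}I_q(u_\alpha)\Big)
\]
satisfies $\limsup_n\ell_n\le-\kappa(E_0)T(q)+\delta$. If $\rho(E_0)\ge\delta$, then also $\liminf_n\ell_n\ge-\kappa(E_0)T(q)-\delta$.
\end{theorem}

In both theorems $b$ is fixed while $n\to\infty$. To leading order in $b$, a typical eigenvector at energy $E$ therefore has
\[
D_q=\frac{b\,\kappa(E)}{\log2}\,\frac{\tau(q)}{q-1}.
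\]
This function is positive and strictly decreasing when $\rho(E)>0$. For $q>\vartheta$ we have $T(q)<\tau(q)$, so the average of $I_q$ exceeds its typical value by a power of $N$. The inequalities $I_{\vartheta+1}/I_\vartheta\le\|u\|_\infty^2\le I_\vartheta^{1/\vartheta}$ show that the largest squared entry decays with the exponent $T(\vartheta)/\vartheta$ in place of $\tau(q)$. We do not prove that the exponents have exact limits at fixed $b$, nor that the exceptional fraction in Theorem~\ref{thm:typ} vanishes at fixed $b$.

We also justify the equation of Levitov, Mirlin and Evers. Let $\Q_n^E$ be the law of an eigenvector of $H_n$ given that its eigenvalue is $E$. This Palm measure is constructed in Section~\ref{sec:palm}.

\begin{theorem}[Kinetic limit]\label{thm:kin}
Let $q>1$. There is a unique family $(\mu_t)_{t\ge0}$ of laws on $[0,1]$ whose Laplace transforms solve
\begin{equation}\label{eq:kin}
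\partial_t\phi_t(\xi)=\int_0^\infty\big[\phi_t(a_1^q\xi)\,\phi_t(a_2^q\xi)-\phi_t(\xi)\big]\frac{dy}{y^2},\qquad\phi_0(\xi)=e^{-\xi}.
\end{equation}
If $\rho(E)>0$, $b\to0$ and $bn\to t>0$, then the law of $I_q$ under $\Q_n^E$ converges weakly to $\mu_{\kappa(E)t}$.
\end{theorem}

\subsection{The branching random walk behind the exponents}\label{sec:brw}
Equation \eqref{eq:kin} is a kinetic-type equation with infinite collision rate. For finite rate, solutions are laws of random sums over a branching random walk \cite{BL,BBM}. Buraczewski, Kolesko and Meiners \cite{BKM} used this to treat exponents beyond the minimizer of the spectral function, which here is $-T(q)/q$. In that regime the extremal particles carry the sum, and its rate freezes, as for directed polymers on trees \cite{DS}. This is the idea that we transfer to eigenvectors.

Let $\kappa>0$ with $b\kappa<1$. Let $Y$ have density $b\kappa y^{-2}$ on $[b\kappa,\infty)$, and put $A_j=a_j(Y)$. Attach independent copies of $(A_1,A_2)$ to the finite words $v$ in the letters $1,2$, and set $w_\varnothing=1$, $w_{vj}=w_vA_j(v)$. The positions $-\log w_v$ form a branching random walk, and
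\[
\sm(q):=\E[A_1^q+A_2^q]=1-b\kappa T(q)+O(b^2).
\]
Define the smoothing transformation $\cT\phi(\xi)=\E[\phi(A_1^q\xi)\phi(A_2^q\xi)]$. If $\phi$ is the Laplace transform of independent variables $X_v\in[0,1]$, independent of the weights, then $\cT^k\phi$ is the Laplace transform of $\sum_{|v|=k}w_v^qX_v$. Since $A_1^q+A_2^q\le1$,
\begin{equation}\label{eq:contr}
\|\cT\phi-\cT\tilde\phi\|_*\le\|\phi-\tilde\phi\|_*,\qquad\text{where }\|f\|_*=\sup_{\xi>0}|f(\xi)|/\xi .
\end{equation}
Metrics of this kind are standard in kinetic theory \cite{TV}.

We use the inequality of von Bahr and Esseen \cite{vBE}: $\E|\sum\xi_i|^p\le2\sum\E|\xi_i|^p$ for martingale differences $\xi_i$ and $1\le p\le2$. The next statement is a version, uniform in $b$, of the classical $L^p$ argument for additive martingales \cite{Big}.

\begin{proposition}\label{prop:brw}
Let $1<q<\vartheta$ and $\epsilon>0$, and let $\kappa$ range over a compact subset of $(0,\infty)$. There are $a,t_0>0$ with the following property. If $b$ is small, $k\ge t_0/b$, and the $X_v$ are i.i.d.\ Bernoulli variables with mean at least $\frac12$, then
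\[
\Prob\Big(\sum_{|v|=k}w_v^qX_v\ge a\,\sm(q)^k\Big)\ge1-\epsilon .
\]
\end{proposition}

\begin{proof}
Choose $p\in(1,2]$ with $pq<\vartheta$. Then $T(pq)>pT(q)$, so
\begin{equation}\label{eq:gap}
\sm(pq)/\sm(q)^p\le1-cb .
\end{equation}
The martingale $M_k=\sm(q)^{-k}\sum_{|v|=k}w_v^q$ satisfies $\E|M_1-1|^p\le Cb$. Two applications of the von Bahr--Esseen inequality give $\E|M_k-1|^p\le Cb\sum_j(1-cb)^j\le C$. For $M_k^X=\sm(q)^{-k}\sum_{|v|=k}w_v^qX_v$, a third application gives $\E|M_k^X-M_k\E X_v|^p\le2$. So $M_k^X$ is bounded in $L^p$ and has mean at least $\frac12$. By H\"older's inequality, $\Prob(M_k^X\ge\frac14)\ge c_1>0$ for all $k\ge0$.

Choose $L$ with $(1-c_1)^L\le\epsilon/3$, and follow the ray $1,11,\dots$ for $\lfloor t_0/b\rfloor$ steps. At each step $A_2\ge\frac12$ with probability $b\kappa$. For large $t_0$, this happens at least $L$ times with probability at least $1-\epsilon/3$. Since $\E\log(1/A_1)\le Cb$, there is $a_0>0$ such that the weights on this part of the ray exceed $2a_0$ with probability at least $1-\epsilon/3$. On these two events, $L$ disjoint independent subtrees have root weight at least $a_0$. Each of them contributes at least $a_0^q\sm(q)^k/4$ with probability at least $c_1$.
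\end{proof}

The main difficulty is that errors accumulate over $n$ scales while $b$ stays fixed. Section~\ref{sec:one} analyses one step of \eqref{eq:rec} with error $o(b)$. Sections~\ref{sec:av} and~\ref{sec:typ} group the scales into stretches of length about $t/b$. On each stretch we lose only a factor that does not depend on $t$, and this loss is negligible in the exponent when $t$ is large.

Constants $c,C$ may depend on $\rho$, on the exponents, and on a lower bound for $\rho(E)$ where one is assumed. They never depend on $b$, $t$, the levels or the energy. The symbols $o(\cdot)$ refer to $b\to0$ with $t$ fixed, uniformly in the levels and the energy. We put $r_0=\lceil10\log_2(1/b)\rceil$.

\section{Reduction to a single scale}\label{sec:one}

The aim of this section is to describe one step of \eqref{eq:rec}. The outcome is Lemma~\ref{lem:res} and Proposition~\ref{prop:step}.

\subsection{Rooted solutions and the Palm measure}\label{sec:palm}
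Let $M$ be Hermitian and let $e$ be a unit vector, the \emph{root}. Let $G^e(z)$ be the inverse of the compression of $M-z$ to $e^\perp$, extended by zero. The \emph{rooted solution} $\psi(z)=e-G^e(z)Me$ satisfies
\[
\langle e,\psi(z)\rangle=1,\qquad(M-z)\psi(z)=\Sigma(z)e
\]
for a scalar $\Sigma(z)$. If $\mu_\gamma$ are the eigenvalues of the compression, then for some $c_\gamma\ge0$
\begin{equation}\label{eq:Z}
\Sigma(z)=\langle e,Me\rangle-z-\sum_\gamma\frac{c_\gamma}{\mu_\gamma-z},\qquad
Z(z):=\|\psi(z)\|^2=1+\sum_\gamma\frac{c_\gamma}{|\mu_\gamma-z|^2}.
\end{equation}

Now let $M=M^0+\operatorname{diag}(\omega_x)_{x\in B}$ with $M^0$ deterministic, and take a coordinate vector $e_x$ as the root. Then $\psi^x(z)$ and $\hat\omega^x(z):=\omega_x-\Sigma^x(z)$ do not depend on $\omega_x$. Let $M^{x,E}$ be $M$ with $\omega_x$ replaced by $\hat\omega^x(E)$. This matrix has the eigenvalue $E$ with eigenvector $\psi^x(E)$.

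A function $F(M,u)$ is \emph{admissible} if it does not change when a scalar is added to $M$ or when $u$ is multiplied by a phase. The first part of the next lemma is spectral averaging \cite{SW}.

\begin{lemma}\label{lem:palm}
For admissible $F\ge0$, the measure $\E\sum_\alpha|u_\alpha(x)|^2F(M,u_\alpha)\delta_{\lambda_\alpha}$ has the density
\[
p^x_F(E)=\E\big[\rho(\hat\omega^x(E))\,F\big(M^{x,E},\psi^x(E)/\|\psi^x(E)\|\big)\big].
\]
If $F\le1$, then $p_F^x\le\|\rho\|_\infty$, and $p_F^x$ is Lipschitz with constant $C|B|^{1/2}$.
\end{lemma}

\begin{proof}
The eigenvalues that contribute are the solutions of $\hat\omega^x(E)=\omega_x$. Between its poles $\hat\omega^x$ increases with derivative $Z(E)=|u(x)|^{-2}$. Changing variables from $\omega_x$ to $E$ gives the formula.

Both $\hat\omega^x(E)-E$ and the value of $F$ depend only on the differences $\omega_y-E$, $y\neq x$. Take these as integration variables. Then $E$ appears only as a common shift in the arguments of $\rho$. Differentiating gives the Lipschitz constant
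\[
\|\rho'\|_\infty+\|\rho\|_\infty\,\E\Big|\sum_{y\ne x}\frac{\rho'}{\rho}(\omega_y)\Big|\le C|B|^{1/2}.\qedhere
\]
\end{proof}

In particular, the eigenvalues of $M$ have intensity at most $\|\rho\|_\infty|B|$, which is Wegner's estimate. We also use Minami's estimate \cite{Min}, valid for arbitrary $M^0$ \cite{CGK}: the number $\mathcal N$ of eigenvalues in an interval $I$ satisfies
\[
\E[\mathcal N(\mathcal N-1)]\le(\pi\|\rho\|_\infty|B||I|)^2 .
\]

For $M=H_n$, let $\langle F\rangle_n^E$ be the average of $p_F^x(E)$ over $x\in B_n$ and over the off-diagonal entries. It is the density of $2^{-n}\E\sum_\alpha F(H_n,u_\alpha)\delta_{\lambda_\alpha}$. Put
\[
\rho_n(E)=\langle1\rangle_n^E,\qquad \Q_n^E[F]=\langle F\rangle_n^E/\rho_n(E).
\]
For $M=H_n$ and the root $e_1$, we write $\rG_n,\psi_n,Z_n,\hat\omega_n$ for $G^e,\psi,Z,\hat\omega^1$. The symmetries of the binary tree preserve the law of $H_n$ and act transitively on $B_n$. Hence
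\begin{equation}\label{eq:avZ}
2^{-n}\E\sum_{\lambda_\alpha\in J}I_q(u_\alpha)=\int_J\E\big[\rho(\hat\omega_n(E))\,Z_n(E)^{1-q}\big]\,dE .
\end{equation}

\subsection{A priori estimates}
We write $G_n(z)=(H_n-z)^{-1}$, $P_S$ for the coordinate projection onto a set $S$, and $\sN(G)=|\tr G|+\|G\|_{\HS}$. The rank-one argument in the next proof is in the spirit of \cite{CGK}.

\begin{lemma}\label{lem:mom}
Let $M=M^0+\sum_{y\in S}\omega_ye_ye_y^*$, where $M^0$ is a deterministic Hermitian operator on a finite-dimensional space containing $\F^S$. Let $G=(M-z)^{-1}$ with $\eta=\im z>0$. Let $D\ge0$ be diagonal and supported on $S$, and let $g,g'$ be independent centered Gaussian vectors with covariance $D$, independent of $M$. For every $p<\infty$, the $L^p$ norms of $\tr DG$, $\langle g,Gg\rangle$ and $\langle g,Gg'\rangle$ are at most $C_p(\tr D+\|D\|/\eta)$.
\end{lemma}

\begin{proof}
Put $U=\tr DG$ and $\beta=\|D\|/\eta$, and take $e_y$ as the root. Then
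\[
G=G^{e_y}(z)+G_{yy}\,\psi(z)\psi(\bar z)^*,\qquad G_{yy}=(\omega_y-\hat\omega^y(z))^{-1},\qquad\im\hat\omega^y(z)=\eta Z(z).
\]
So $U=U_y+U_y'$, where $U_y$ does not depend on $\omega_y$ and $|U_y'|\le\beta\,|G_{yy}|\im\hat\omega^y(z)$. It follows that
\[
|U'_y|\le\beta,\qquad |G_{yy}U_y'|\le\beta\im G_{yy}.
\]
Let $\E_y$ denote integration over $\omega_y$. By (A), $|\E_yG_{yy}|\le C$. Expanding around $U_y$, we get for integers $k\ge1$
\[
\big|\E_y[G_{yy}U^{k-1}\bar U^k]\big|\le C_k(|U_y|+\beta)^{2k-1}\le C_k\E_y(|U|+2\beta)^{2k-1}.
\]
Multiply by $D_{yy}$ and sum over $y$. This gives $\|U\|_{2k}^{2k}\le C_k\tr D\,(\|U\|_{2k}+2\beta)^{2k-1}$, which proves the bound for $U$.

Given $M$, the variables $\langle g,Gg\rangle-U$ and $\langle g,Gg'\rangle$ have $L^p$ norm at most $C_p\|D^{1/2}GD^{1/2}\|_{\HS}\le C_p(\beta\im U)^{1/2}$. This proves the other two bounds.
\end{proof}

\begin{lemma}\label{lem:apriori}
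Let $m\le n$ and $\eta=\im z\ge\eps_m$.
\begin{itemize}
\item[(a)] For $\nu\in(0,1)$ and $E\in\R$, $\E\,\sN(G_n(E))^\nu+\E\,\sN(\rG_n(E))^\nu\le C_\nu2^{n\nu}$.
\item[(b)] For every $p>0$, $\E[(Z_m(z)/Z_n(z))^p\mid H_m]\le C_p$.
\item[(c)] $\E\big[|\tr P_{B_m}G_n(z)-\tr G_m(z)|\bigm|H_m\big]\le C\eps_m\eta^{-1}\im\tr G_m(z)$. The same holds with $\rG$ in place of $G$.
\item[(d)] $\sup_{r,E}|\rho_r(E)-\rho(E)|=o(1)$, and $|\rho_{r+1}(E)-\rho_r(E)|\le Cb^2$ for $r\ge r_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $y\ge2$ and $z'=E+\ii2^{-n}$. By Wegner's estimate, no eigenvalue is within $2^{-n}/y$ of $E$, except with probability $C/y$. Summing over the eigenvalues outside this interval,
\[
\E\sum|\lambda-E|^{-2}\le C4^ny,\qquad\E\sum\big|(\lambda-E)^{-1}-(\lambda-z')^{-1}\big|\le C2^n\log y .
\]
Lemma~\ref{lem:mom} gives $\E|\tr G_n(z')|\le C2^n$. Hence $\Prob(\sN(G_n(E))>2^ny)\le Cy^{-1}\log y$. The same proof applies to $\rG_n$.

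For (b) and (c) we may assume $m<n$. Put $S=B_n\setminus B_m$, and let $W$ be the $B_m\times S$ part of $H_n$. Its rows are i.i.d.\ Gaussian with a diagonal covariance $D$, where $\tr D\le2b\eps_m$ and $\|D\|=\eps_m^2$. So for orthonormal vectors $e^j\in\F^{B_m}$ determined by $H_m$, the vectors $g_j=W^*e^j$ are independent with covariance $D$. They are also independent of $(1-\sum_je^je^{j*})W$. For this $D$, the bound in Lemma~\ref{lem:mom} is at most $C_p\eps_m$.

(b) Write $\psi=\psi_m(z)$, extended by zero, and $\psi'=\psi_n(z)$. Choose at most two vectors $e^j$ whose complex span contains $\psi$. Put
\[
\tilde H=H_n-\sum_j(e^jg_j^*+g_je^{j*}),
\]
and let $\tilde G$ be the matrix $G^{e_1}(z)$ of $\tilde H$. It is independent of the $g_j$ given $H_m$. The vector $\psi$ is the rooted solution of $\tilde H$. Therefore
\begin{equation}\label{eq:rank}
\psi-\psi'=\sum_j\tilde G(\alpha_jg_j+c_je^j),\qquad\alpha_j=\langle e^j,\psi'\rangle,\quad c_j=\langle g_j,\psi'\rangle .
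\end{equation}
Let $f=P_S\tilde G\sum_jc_je^j$. Since $P_S\psi=0$, \eqref{eq:rank} gives
\[
\|f\|\le\|\psi'\|\Big(1+\sum_j\|\tilde Gg_j\|\Big),\qquad c_i=-\sum_j\alpha_j\langle g_i,\tilde Gg_j\rangle-\langle g_i,f\rangle .
\]
Let $\Pi$ be the orthogonal projection onto the span of the vectors $P_S\tilde Ge^j$. Then $|\langle g_i,f\rangle|\le\|\Pi g_i\|\|f\|$. Inserting these bounds and $\|\tilde G\|\le1/\eta$ into \eqref{eq:rank}, we obtain
\[
\frac{\|\psi\|}{\|\psi'\|}\le\Big(1+\sum_j\|\tilde Gg_j\|\Big)\Big(1+\frac1\eta\sum_i\|\Pi g_i\|\Big)+\frac1\eta\sum_{i,j}|\langle g_i,\tilde Gg_j\rangle| .
\]
Here $\|\tilde Gg_j\|^2=\im\langle g_j,\tilde Gg_j\rangle/\eta$. Also, $\Pi$ has rank at most two and is independent of $g_i$, so $\|\Pi g_i\|$ has $L^p$ norm at most $C_p\eps_m$. Lemma~\ref{lem:mom} now bounds all moments of the right-hand side.

(c) Let $(\lambda,e)$ be an eigenpair of $H_m$ and $g=W^*e$. Then $\langle e,G_n(z)e\rangle=(\lambda-z-f)^{-1}$, where $f=\langle g,G^e(z)g\rangle$ and $G^e$ refers to $H_n$. The matrix $G^e(z)$ is independent of $g$ given $H_m$. Since $|\lambda-z-f|\ge\eta$,
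\[
\Big|\frac1{\lambda-z-f}-\frac1{\lambda-z}\Big|\le\frac{|f|(1+|f|/\eta)}{|\lambda-z|^2}.
\]
By Lemma~\ref{lem:mom}, the numerator has conditional mean at most $C\eps_m$. Sum over the eigenpairs. Deleting the site $1$ does not affect the argument.

(d) Take $z=E+\ii2^{-3r/4}$. By (c) and the symmetry between the two halves of $B_{r+1}$, the Stieltjes transforms of $\rho_r$ and $\rho_{r+1}$ at $z$ differ by at most $C2^{-r/4}$. Both densities are bounded and Lipschitz with constant $C2^{r/2}$. So they differ from their Poisson integrals at $z$ by at most $C(r+1)2^{-r/4}$. Thus
\[
|\rho_{r+1}(E)-\rho_r(E)|\le C(r+1)2^{-r/4},
\]
which gives the second claim. As this bound is summable, it suffices to prove the first claim for fixed $r$. We have $\rho_r(E)=\E\rho(\hat\omega_r(E))$ and $|\hat\omega_r(E)-E|\le\|h\|^2\|\rG_r(E)\|$, where $h$ is the off-diagonal part of the first column of $H_r$. Now use $\E\|h\|^2\le2b^2$ and (a).
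\end{proof}

\subsection{Coupling two blocks}
The coupling in \eqref{eq:rec} is much larger than the level spacing in operator norm. We therefore switch it on along a Brownian motion and follow the resolvent, a device used for this ensemble in \cite{vSW1}.

Let $M_1,M_2$ be deterministic Hermitian matrices of size $2^r$. Let $G,\psi,\Sigma$ be the rooted objects of $M_1$ at $z=0$ for some root $e$, and let $G'=M_2^{-1}$. We assume that these exist. With a standard Gaussian matrix $V$, put
\[
R=1+2^{-r}\sN(G),\qquad R'=1+2^{-r}\sN(G'),
\]
\[
M=\begin{pmatrix}M_1&\eps_rV\\\eps_rV^*&M_2\end{pmatrix},\qquad\psi^0=\psi\oplus(-\eps_rG'V^*\psi).
\]
Let $\psi',\Sigma'$ be the rooted objects of $M$, and let $P,P'$ be the projections onto the two halves.

\begin{lemma}\label{lem:ito}
There is a random variable $\Delta\in[0,\infty]$ with
\[
\E\min(1,\Delta)\le Cb^{6/5}R^{3/5}R'^{\,9/10}
\]
such that the following holds on $\{\Delta\le\frac14\}$.
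\begin{itemize}
\item[(a)] $\|\psi'-\psi^0\|\le\Delta\|\psi\|$ and $|\Sigma'-\Sigma|\le\Delta2^{-r}\|\psi\|^2$.
\item[(b)] If $M_1e=0$, there are a real $\zeta$ with $|\zeta|\le2^{-r}$ and a vector $\varphi$ with $(M-\zeta P)\varphi=0$ and $\|\varphi-\psi^0\|\le\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\sigma=b\sqrt{RR'}$. If $\sigma>1$, take $\Delta=\infty$. Otherwise replace $M$ by $LML$, where $L=(2^rR)^{1/2}P+(2^rR')^{1/2}P'$. The coupling becomes $\sigma V$, and now $\sN(G),\sN(G')\le1$. The scalars $\Sigma,\Sigma'$ are multiplied by $2^rR$. The second components of $\psi'$ and $\psi^0$ are multiplied by $(R/R')^{1/2}$. We work with these rescaled objects.

Let $W_s$, $s\in[0,1]$, be the off-diagonal part of $M$ with $V$ replaced by a matrix Brownian motion ending at $V$. Let $G_s,\psi_s,\Sigma_s$ be the corresponding rooted objects. It\^o's formula gives
\begin{align*}
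dG_s&=-G_s\,dW_s\,G_s+G_s\mathcal S_sG_s\,ds,\\
d\psi_s&=-G_s\,dW_s\,\psi_s+G_s\mathcal S_s\psi_s\,ds,\\
d\Sigma_s&=\langle\psi_s,dW_s\,\psi_s\rangle-\langle\psi_s,\mathcal S_s\psi_s\rangle\,ds .
\end{align*}
Here $\mathcal S_s=\sigma^2\big(\tr(P'G_s)P+\tr(PG_s)P'\big)$, plus $\sigma^2(PG_sP'+P'G_sP)$ if $\F=\R$.

Write $[G]=\|G\|_{\HS}+|\tr PG|+|\tr P'G|$, so that $[G_0]\le2$. Stop the process at the first time $s_*$ when $[G_s]=3$ or $\|\psi_s\|=2\|\psi\|$. Before that time $\|\mathcal S_s\|\le C\sigma^2$. For matrices $K_1,K_2$, the quadratic variations of $K_1\,dW_s\,K_2$ and $\tr(K_1\,dW_s)$ grow at rates at most $C\sigma^2\|K_1\|_{\HS}^2\|K_2\|_{\HS}^2$ and $C\sigma^2\|K_1\|_{\HS}^2$. Hence the stopped process satisfies
\begin{equation}\label{eq:first}
\E[G_s-G_0]^2+\E\|\psi_s-\psi\|^2/\|\psi\|^2\le C\sigma^2 ,
\end{equation}
and in particular $\Prob(s_*\le1)\le C\sigma^2$.

We have $\psi^0=\psi-G_0W_1\psi$. The martingale part of $\psi_s-\psi+G_0W_s\psi$ has the differential
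\[
-G_s\,dW_s(\psi_s-\psi)-(G_s-G_0)\,dW_s\,\psi .
\]
The martingale part of $\Sigma_s$ has quadratic variation rate at most $C\sigma^2\|\psi\|^2\|\psi_s-\psi\|^2$, because $P'\psi=0$. All drifts are of order $\sigma^2$. By \eqref{eq:first},
\[
\Delta_0:=\frac{\|\psi'-\psi^0\|}{\|\psi\|}+\frac{|\Sigma'-\Sigma|}{\|\psi\|^2}\qquad\text{satisfies}\qquad\E[\Delta_0^2;\,s_*>1]\le C\sigma^4 .
\]
Put $\Delta=20\sqrt{R'}\Delta_0$ on $\{s_*>1\}$ and $\Delta=\infty$ otherwise. Then $\E\min(1,\Delta)\le C\min(1,b^2RR'^{\,3/2})$, and $\min(1,x)\le x^{3/5}$ gives the stated bound. Undoing the scaling proves (a).

In case (b) we have $\psi=e$ and $\Sigma=0$, so $|\Sigma'|\le\Delta_0<\frac16$. For $|\zeta|\le\frac16$, the compression of $M-\zeta P$ to $e^\perp$ has an inverse of norm at most $6$. Its rooted solution $\varphi_\zeta$ therefore satisfies $\|\varphi_\zeta-\psi'\|\le12|\zeta|$. The associated scalar $\Sigma$ has derivative $-\|P\varphi_\zeta\|^2\le-1$ in $\zeta$. So it vanishes at some $\zeta$ with $|\zeta|\le\Delta_0$. Undoing the scaling proves (b).
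\end{proof}

Let $g$ be a standard Gaussian vector independent of $H_r'$, and put
\[
\chi=-\eps_r(H_r'-E)^{-1}g=-\sum_\beta\chi^\beta,\qquad\chi^\beta=\frac{\eps_r\langle u'_\beta,g\rangle}{\lambda'_\beta-E}\,u'_\beta ,
\]
where $(\lambda'_\beta,u'_\beta)$ are the eigenpairs of $H_r'$. Wegner's estimate gives
\begin{equation}\label{eq:log}
\E\log(1+\|\chi\|^2)\le\E\sum_\beta\log(1+\|\chi^\beta\|^2)\le Cb .
\end{equation}

\begin{lemma}\label{lem:res}
Let $r\ge r_0$. Let $h(H_r',\chi)$ be admissible, with $|h|\le1$, $h(\cdot,0)=0$ and
\[
|h(\cdot,\chi)-h(\cdot,\tilde\chi)|\le\min(1,\|\chi\|+\|\tilde\chi\|)\,\|\chi-\tilde\chi\| .
\]
Put $h_y(M,u)=h(M,yu)$. Then
\[
\E\,h(H_r',\chi)=2b\,\E|g_{12}|\int_0^\infty\langle h_y\rangle_r^E\,\frac{dy}{y^2}+O(b^{9/8}).
\]
\end{lemma}

\begin{proof}
We suppress the first argument of $h$. Call $\beta$ \emph{near} if $|\lambda_\beta'-E|\le b^{3/4}2^{-r}$, and split $\chi=\chi_{\rm near}+\chi_{\rm far}$ accordingly. Wegner's estimate gives $\E\|\chi_{\rm far}\|^2\le Cb^{5/4}$, and \eqref{eq:log} gives $\E\min(1,\|\chi_{\rm near}\|^2)\le Cb$. By Cauchy--Schwarz, $\E|h(\chi)-h(\chi_{\rm near})|\le Cb^{9/8}$.

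By Minami's estimate, replacing $h(\chi_{\rm near})$ by $\sum_{\beta\text{ near}}h(\chi^\beta)$ costs $O(b^{3/2})$. The mean of this sum is
\[
2^r\int_{|\lambda-E|\le b^{3/4}2^{-r}}\E\big\langle h_{\eps_r|g_{12}|/|\lambda-E|}\big\rangle_r^\lambda\,d\lambda .
\]
Replacing $\langle\cdot\rangle_r^\lambda$ by $\langle\cdot\rangle_r^E$ costs $O(2^{-r/2})$ by Lemma~\ref{lem:palm}. Extending the integral to $\R$ then costs $O(b^{5/4})$, since $|h_y|\le y^2$. Finally substitute $y=\eps_r|g_{12}|/|\lambda-E|$.
\end{proof}

\begin{proposition}\label{prop:step}
Let $r\ge r_0$. Let $F(H_r,H_r',\varphi)\in[0,1]$ be Lipschitz in the unit vector $\varphi\in\F^{B_{r+1}}$ with constant $C$. Suppose that $F$ is unchanged by a phase of $\varphi$, by adding a scalar to $H_r$ or to $H_r'$, and by exchanging the two halves. Put
\[
\bar F(H_r,u)=\E\Big[F\Big(H_r,H_r',\frac{u\oplus\chi}{\sqrt{1+\|\chi\|^2}}\Big)\Big],
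\]
where the expectation is over $(H_r',\chi)$. Then $\langle F\rangle_{r+1}^E=\langle\bar F\rangle_r^E+O(b^{6/5})$.
\end{proposition}

\begin{proof}
Put $G'=(H_r'-E)^{-1}$ and $\tilde H=H_r-\eps_r^2V_rG'V_r^*$. For $f\in\F^{B_r}$, let $\iota f$ be the normalization of $f\oplus(-\eps_rG'V_r^*f)$. Let $(\mu_\alpha,f_\alpha)$ be the eigenpairs of $\tilde H$. Apply Lemma~\ref{lem:palm} to $\tilde H$, conditionally on everything except the diagonal of $H_r$. It shows that
\[
2^{-r}\,\E\sum_\alpha F(H_r,H_r',\iota f_\alpha)\,\delta_{\mu_\alpha}
\]
has a density $p$ with Lipschitz constant $C2^{r/2}$.

For a root $x\in B_r$ and the energy $E$, the matrices $\tilde H$ and $H_{r+1}$ have the same value $\hat\omega^x(E)$, and their rooted solutions correspond under $\iota$. By the symmetry between the halves, $p(E)=\langle F\rangle_{r+1}^E$. So $\langle F\rangle_{r+1}^E$ is within $C2^{-r/4}$ of the mean of $p$ over the interval $I$ with center $E$ and length $2^{-3r/4}$.

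For each eigenpair $(\lambda,u)$ of $H_r$, apply Lemma~\ref{lem:ito}(b) with $M_1=H_r-\lambda$, $M_2=H_r'-E$ and $e=u$. If $\Delta\le\frac14$, then $P\varphi$ is an eigenvector of $\tilde H$ with eigenvalue $\lambda+\zeta$, and $\iota P\varphi=\varphi/\|\varphi\|$. Since $\|P\varphi-u\|\le\frac14$, different $u$ give different eigenvectors of $\tilde H$. Moreover $\psi^0$ has the form $u\oplus\chi$. Let $I'$ be $I$ shortened by $2^{-r}$ at both ends. As $F\ge0$, we obtain
\[
\int_Ip\ge\int_{I'}\Big(\langle\bar F\rangle_r^\lambda-Cb^{6/5}\langle R^{3/5}\rangle_r^\lambda\,\E R'^{\,9/10}\Big)d\lambda .
\]

If $u$ is proportional to $\psi^x(\lambda)$, then the inverse of $H_r-\lambda$ on $u^\perp$ equals $(1-uu^*)G^{e_x}(\lambda)(1-uu^*)$. So both moments are bounded, by Lemmas~\ref{lem:palm} and~\ref{lem:apriori}(a). The function $\bar F$ is admissible, so $\langle\bar F\rangle_r^\lambda$ is Lipschitz in $\lambda$ with constant $C2^{r/2}$. Hence $\langle F\rangle_{r+1}^E\ge\langle\bar F\rangle_r^E-Cb^{6/5}$. The reverse inequality follows by applying this to $1-F$ and using Lemma~\ref{lem:apriori}(d).
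\end{proof}

\section{Averaged moments}\label{sec:av}

In this section we prove Theorem~\ref{thm:av}, starting from \eqref{eq:avZ}. Fix $J=[E_0,E_0+b)$, and let $E$ be uniform on $J$ and independent of $H$. Put $R_r=1+2^{-r}\sN(\rG_r(E))$.

Apply Lemma~\ref{lem:ito}(a) to \eqref{eq:rec} with the root $e_1$. The vector $V_r^*\psi_r(E)/\|\psi_r(E)\|$ is standard Gaussian given $E$, $H_r$ and $H'_r$. We obtain variables $\Delta_r$, and vectors $\chi_r$ which, given $E$, are independent and distributed as in Lemma~\ref{lem:res}. The vectors $\chi_r$, $r\ge m$, are also independent of $H_m$ given $E$. By Lemma~\ref{lem:apriori}(a),
\begin{equation}\label{eq:Delta}
\E[\min(1,\Delta_r)\mid E,H_r]\le Cb^{6/5}R_r^{3/5}.
\end{equation}
On $\{\Delta_r\le\frac14\}$ we have
\begin{equation}\label{eq:walk}
\frac{Z_{r+1}(E)}{Z_r(E)}=(1+\|\chi_r\|^2)\,e^{O(\Delta_r)},\qquad|\hat\omega_{r+1}(E)-\hat\omega_r(E)|\le\Delta_r2^{-r}Z_r(E).
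\end{equation}
By \eqref{eq:log}, \eqref{eq:Delta} and Lemma~\ref{lem:apriori}(a), little happens before level $r_0$. For each fixed energy, with probability $1-o(1)$,
\begin{equation}\label{eq:start}
Z_{r_0}(E)\le1+b^{1/2},\qquad|\hat\omega_{r_0}(E)-E|\le b^{1/2}.
\end{equation}

The mean of $Z_n^{1-q}$ is carried by exponentially unlikely events, so we need estimates conditional on the past. We obtain them by revealing $E$ one binary digit at a time.

Divide $J$ into $2^m$ intervals of length $\eps_m$, and let $J_m$ be the one containing $E$. Let $z_m$ be the midpoint of $J_m$ plus $\ii\eps_m$, and put
\[
\cG_m=\sigma(H_m,J_m),\qquad\hat Z_m=Z_m(z_m),\qquad\Lambda_m=1+2^{-m}|\tr\rG_m(z_m)| .
\]
For $n\ge m$, both $E$ and $z_n$ are within $1.2\,\eps_m$ of $z_m$. So \eqref{eq:Z} gives
\begin{equation}\label{eq:comp1}
Z_m(E)\ge c\hat Z_m,\qquad\hat Z_n\ge cZ_n(z_m).
\end{equation}
Call the level $m$ \emph{regular} if $\Lambda_m\le b^{-1/2}$. A pole of $\rG_m$ within $2\eps_m$ of $z_m$ would force $\Lambda_m\ge1/(4b)$. Hence at a regular level \eqref{eq:Z} also gives
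\begin{equation}\label{eq:comp2}
Z_m(E)\le C\hat Z_m,\qquad|\hat\omega_m(E)-\hat\omega_m(z_m)|\le C\eps_m\hat Z_m .
\end{equation}

\begin{lemma}\label{lem:drift}
For $n\ge m$ and $\nu\in(0,1)$,
\[
\E[R_n^\nu+\Lambda_n^\nu\mid\cG_m]\le C_\nu(1+2^{m-n}\Lambda_m/b)^\nu .
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:mom} with $D=P_{B_n\setminus B_m}$, Lemma~\ref{lem:apriori}(c), and the identity $\|\rG_n(z_m)\|_{\HS}^2=\im\tr\rG_n(z_m)/\eps_m$. Together they give
\begin{equation}\label{eq:Nz}
\E[\sN(\rG_n(z_m))\mid\cG_m]\le C(2^n+2^m\Lambda_m/b).
\end{equation}

Let $f$ be a holomorphic self-map of the upper half-plane. The harmonic function $\operatorname{Re}(-\ii f)^\nu$ lies between $\cos(\pi\nu/2)|f|^\nu$ and $|f|^\nu$. The Poisson kernel of $z_m$ is at least $c/\eps_m$ on $J_m$. By the Schwarz--Pick lemma, the values of $|f|$ at points of bounded hyperbolic distance are comparable. Hence, for $0\le y\le\eps_m$,
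\begin{equation}\label{eq:kolm}
\frac1{\eps_m}\int_{J_m}|f(E+\ii y)|^\nu dE\le C_\nu|f(z_m)|^\nu .
\end{equation}
Take $f=\tr\rG_n$ and $y=\eps_n$. Since $|f(z_n)|\le C|f(E+\ii\eps_n)|$, \eqref{eq:Nz} gives the bound for $\Lambda_n$.

Next take $f=\langle g,\rG_ng\rangle$ and $y=0$, with an independent standard Gaussian vector $g$. All $L^p$ norms, $0<p<\infty$, of a Gaussian polynomial of degree two are comparable \cite[Chapters 5 and 6]{Jan}. So $\E_g|\langle g,Gg\rangle|^\nu$ is comparable to $\sN(G)^\nu$ for these matrices. Averaging \eqref{eq:kolm} over $g$ gives the bound for $R_n$.
\end{proof}

Fix $t\ge1$ and put $K=\lceil t/b\rceil$. A \emph{stretch} is a pair of levels $(m,n)$ with $m\ge r_0$ and $K\le n-m\le2K$. We call it \emph{fine} if $n$ is regular and
\[
\hat Z_n\le\hat Z_m/b,\qquad|\hat\omega_n(z_n)-\hat\omega_m(z_m)|\le2^{-m}\hat Z_m/b .
\]
This event belongs to $\cG_n$. Put
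\[
\Xi=(\hat Z_n/\hat Z_m)^{1-q},\qquad\gamma_{m,n}=e^{-b(n-m)\kappa(E_0)T(q)}.
\]
By \eqref{eq:comp1} and Lemma~\ref{lem:apriori}(b), whether or not $m$ is regular,
\begin{equation}\label{eq:UI}
\E[\Xi^2\mid\cG_m]\le C .
\end{equation}

\begin{lemma}\label{lem:stretch}
Let $b$ be small, depending on $t$. If $(m,n)$ is a stretch, then on the event that $m$ is regular,
\[
c\,\gamma_{m,n}\le\E[\Xi;\ (m,n)\text{ fine}\mid\cG_m]\le\E[\Xi\mid\cG_m]\le C\gamma_{m,n}.
\]
\end{lemma}

\begin{proof}
Put $\Pi=\prod_{r=m}^{n-1}(1+\|\chi_r\|^2)$. By Lemma~\ref{lem:res}, Lemma~\ref{lem:apriori}(d) and \eqref{eq:T},
\[
\E[\Pi^{1-q}\mid\cG_m]=(1+o(1))\,\gamma_{m,n}.
\]
By \eqref{eq:Delta} and Lemma~\ref{lem:drift},
\[
\sum_{r=m}^{n-1}\E[\min(1,\Delta_r)\mid\cG_m]\le Cb^{6/5}\big(K+b^{-9/10}\big)=o(1).
\]
Let $\Omega$ be the event that $\sum_r\Delta_r\le\frac14$, that $\Pi\le b^{-1/2}$, and that $n$ is regular. The last display, \eqref{eq:log} and Lemma~\ref{lem:drift} give $\Prob(\Omega^c\mid\cG_m)=o(1)$.

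On $\Omega$, the relations \eqref{eq:walk}, \eqref{eq:comp1} and \eqref{eq:comp2} show that $c\Pi\le\hat Z_n/\hat Z_m\le C\Pi$ and that the stretch is fine. The event $\Omega^c$ contributes $o(1)$ to the conditional mean of $\Pi^{1-q}\le1$. By \eqref{eq:UI}, it also contributes $o(1)$ to that of $\Xi$. Since $\gamma_{m,n}\ge e^{-Ct}$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:av}]
For large $n$, divide the levels from $r_0$ to $n$ into consecutive stretches. There are at most $n/K\le bn/t$ of them.

\emph{Upper bound.} Put $\Psi_m=\hat Z_m^{1-q}(1+b^{1/16}\Lambda_m^{1/4})$, and let $(m,m')$ be a stretch. If $m$ is not regular, then $b^{1/8}\Lambda_m^{1/4}\ge1$. So Lemma~\ref{lem:stretch} and \eqref{eq:UI} give
\[
\E[\Xi\mid\cG_m]\le C\gamma_{m,m'}+Cb^{1/8}\Lambda_m^{1/4}.
\]
Cauchy--Schwarz, \eqref{eq:UI} and Lemma~\ref{lem:drift} give
\[
\E[\Xi\Lambda_{m'}^{1/4}\mid\cG_m]\le C+C(2^{-K}/b)^{1/4}\Lambda_m^{1/4}.
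\]
Together these yield $\E[\Psi_{m'}\mid\cG_m]\le C\gamma_{m,m'}\Psi_m$ for small $b$. Iterate this and use \eqref{eq:avZ} and \eqref{eq:comp1}. The result is
\[
\limsup_n\ell_n\le-\kappa(E_0)T(q)+C/t .
\]
Choose first $t$ large and then $b$ small.

\emph{Lower bound.} Apply \eqref{eq:start}, Lemma~\ref{lem:drift} with $m=0$, \eqref{eq:comp1} and \eqref{eq:comp2}. With probability $1-o(1)$, the level $r_0$ is regular, $\hat Z_{r_0}\le C$, and $|\hat\omega_{r_0}(z_{r_0})-E_0|\le b^{1/3}$.

Let $\Omega'$ be the event that this holds and that all stretches are fine. Lemma~\ref{lem:stretch} gives
\[
\E[\hat Z_n^{1-q};\Omega']\ge c^{1+n/K}e^{-bn\kappa(E_0)T(q)}.
\]
Since $1/b\le2^{K/2}$, on $\Omega'$ we have $\hat Z_m\le C2^{(m-r_0)/2}$ at the ends of all stretches. Summing the increments of $\hat\omega$ and using \eqref{eq:comp2}, we get
\[
|\hat\omega_n(E)-E_0|\le b^{1/3}+C2^{-r_0}/b .
\]
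Hence $\rho(\hat\omega_n(E))\ge\delta/2$ and $Z_n(E)\le C\hat Z_n$ on $\Omega'$. Now \eqref{eq:avZ} gives $\liminf_n\ell_n\ge-\kappa(E_0)T(q)-C/t$.
\end{proof}

\section{The kinetic equation and typical eigenvectors}\label{sec:typ}

Fix $c_0>0$ and an energy $E$ with $\rho(E)\ge c_0$. We use the branching random walk of Section~\ref{sec:brw} with $\kappa=\kappa(E)$.

\subsection{Derivation of the smoothing transformation}
Fix $m\ge r_0$. Let $\Theta_m(H_m,\cdot)$ be the $2q$-th power of a seminorm that is dominated by the Euclidean norm and is unchanged when a scalar is added to $H_m$. For $r\ge m$ put
\[
\Theta_r(H_r,u)=\sum_B\Theta_m(H|_B,u|_B),\qquad\phi_r(\xi)=\Q_r^E[e^{-\xi\Theta_r}],
\]
where $B$ runs through the blocks of level $m$ in $B_r$. Then $\Theta_r^{1/(2q)}$ is again a seminorm dominated by the Euclidean norm.

\begin{proposition}\label{prop:smooth}
Uniformly in $r\ge m$ and in $\Theta_m$, we have $\|\phi_{r+1}-\cT\phi_r\|_*=o(b)$. Consequently
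\begin{equation}\label{eq:iter}
\|\phi_{m+k}-\cT^k\phi_m\|_*=o(1)\qquad\text{for }k\le2\lceil t/b\rceil .
\end{equation}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:step} to $F=(1-e^{-\xi\Theta_{r+1}})/\xi$, whose Lipschitz constant is at most $2q$. At the normalization of $u\oplus\chi$, this function equals
\[
f(\chi)=\frac1\xi\bigg(1-\exp\Big(-\xi\,\frac{\Theta_r(H_r,u)+\Theta_r(H_r',\chi)}{(1+\|\chi\|^2)^q}\Big)\bigg).
\]
The local Lipschitz constant of $f$ is at most $C\min(1,\|\chi\|)$. So for fixed $(H_r,u)$, Lemma~\ref{lem:res} applies to a constant multiple of $f(\chi)-f(0)$. Average over $(H_r,u)$, divide by $\rho_r(E)$, and use $\rho_{r+1}(E)/\rho_r(E)=1+O(b^2)$. This gives
\[
\phi_{r+1}(\xi)-\phi_r(\xi)=2b\,\E|g|\,\rho_r(E)\int_0^\infty\big[\phi_r(a_1^q\xi)\phi_r(a_2^q\xi)-\phi_r(\xi)\big]\frac{dy}{y^2}+O(b^{9/8}\xi).
\]
The bracket is bounded in modulus by $C\xi\min(1,y^2)$. So, at a cost $o(b)\xi$, we may replace $\rho_r$ by $\rho$ and restrict the integral to $y\ge b\kappa$. This is the first claim. The second follows from \eqref{eq:contr}.
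\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kin}]
Take $m=r_0$ and $\Theta_m=I_q$, so that $\Theta_r=I_q$ for all $r\geq m$. We have $I_q(\psi_m/\|\psi_m\|)\ge Z_m^{-q}$. By \eqref{eq:start} and Lemma~\ref{lem:palm}, $\phi_m(\xi)\to e^{-\xi}$ as $b\to0$.

The last display in the previous proof shows that the functions $\phi_r(\xi)$, in the variables $b\kappa(r-m)$ and $\xi$, are asymptotically equicontinuous on compact sets. It also shows that every subsequential limit solves \eqref{eq:kin}. Since $br_0\to0$, it remains to prove uniqueness, for which we follow the cutoff argument of \cite{TV}.

Let $d(t)\le1$ be the $\|\cdot\|_*$-distance between two solutions. The range $y\le\epsilon$ contributes at most $C\epsilon\xi$ to \eqref{eq:kin}. The remaining range has total rate $1/\epsilon$. Since $a_1^q+a_2^q\le1$, Duhamel's formula gives
\[
d(t)\le\int_0^te^{-(t-s)/\epsilon}\big(d(s)/\epsilon+C\epsilon\big)\,ds .
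\]
Hence $d(t)\le C\epsilon t$ for every $\epsilon>0$.
\end{proof}

\subsection{Iteration over all scales}
Proposition~\ref{prop:smooth} rests on approximations in the Euclidean norm, which are too coarse to control $I_q$ when $N$ is large. We therefore apply it to coordinates in the eigenbases of smaller blocks, and return to $I_q$ by an exact symmetry.

\begin{proposition}\label{prop:lower}
Let $1<q<\vartheta$ and $\delta>0$. For every sufficiently small $b$ and all large $n$, uniformly in $E$ with $\rho(E)\ge c_0$,
\[
\Q_n^E\big(I_q<e^{-bn(\kappa(E)T(q)+\delta)}\big)\le\delta .
\]
\end{proposition}

\begin{proof}
Put $\epsilon=\min(\delta,\frac12)/3$. Take $a,t_0$ from Proposition~\ref{prop:brw} and $p$ as in \eqref{eq:gap}. Let $t\ge t_0$ be large and $K=\lceil t/b\rceil$. We claim that for small $b$, all $m\ge r_0$, all $k\in[K,2K]$ and all $y>0$,
\begin{equation}\label{eq:ind}
\Q_m^E(I_q\ge y)\ge\tfrac12\quad\Longrightarrow\quad\Q_{m+k}^E\big(I_q\ge\tfrac a8\,\sm(q)^ky\big)\ge1-3\epsilon .
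\end{equation}

Call an eigenvector $f$ of a block $H|_B$ of level $m$ \emph{good} if $I_q(f)\ge y$. For a unit vector $u\in\F^{B_{m+k}}$ put
\[
\theta_B=\max\{|\langle f,u|_B\rangle|^{2q}:f\text{ good in }B\},\qquad\Theta=\sum_B\theta_B,\qquad\Theta'=\sum_B\theta_B^p ,
\]
with $\max\emptyset=0$. Proposition~\ref{prop:smooth} applies to $\Theta$, and to $\Theta'$ with $pq$ in place of $q$. At level $m$, both are Bernoulli variables under $\Q_m^E$, with mean at least $\frac12$.

By \eqref{eq:iter} and the compactness of the set of laws on $[0,1]$, the L\'evy distance between the laws of $\Theta$ and $\sum_{|v|=k}w_v^qX_v$ is $o(1)$. Since $\sm(q)^k\ge e^{-Ct}$, Proposition~\ref{prop:brw} gives the first of the bounds
\begin{equation}\label{eq:two}
\Q_{m+k}^E\big(\Theta\ge\tfrac a2\sm(q)^k\big)\ge1-2\epsilon,\qquad\Q_{m+k}^E[\Theta']\le\sm(pq)^k+o(1).
\end{equation}
The second follows by letting $\xi\to0$ in \eqref{eq:iter}.

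Let $O$ multiply each eigenvector of each block of level $m$ by an independent fair sign. Conjugation by $O$ fixes these blocks. Between two such blocks the entries of $H$ are i.i.d.\ Gaussian, so $OH_{m+k}O$ has the same law as $H_{m+k}$. Therefore $I_q(u)$ and $I_q(Ou)$ have the same law under $\Q_{m+k}^E$. Here the continuity in Lemma~\ref{lem:palm} extends the identity from almost every $E$ to every $E$.

Suppose $\theta_B>0$. Write $(Ou)|_B=f_1+f_2$, where $f_1$ is the component along the good eigenvector that attains $\theta_B$. The vector $f_2$ is symmetric and independent of $f_1$, and
\[
\|f_1+f_2\|_{2q}+\|f_1-f_2\|_{2q}\ge2\|f_1\|_{2q}.
\]
So $I_q((Ou)|_B)\ge y\theta_B$ with probability at least $\frac12$, independently for different blocks $B$. By the von Bahr--Esseen inequality, given $H_{m+k}$ and $u$,
\[
\Prob\big(I_q(Ou)<y\Theta/4\big)\le2\cdot4^p\,\Theta'/\Theta^p .
\]
By \eqref{eq:two} and \eqref{eq:gap}, the conclusion of \eqref{eq:ind} thus fails with probability at most $2\epsilon+Ca^{-p}e^{-ct}+o(1)$. This is at most $3\epsilon$ if $t$ is large and then $b$ is small. So \eqref{eq:ind} holds.

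At level $r_0$ we always have $I_q\ge2^{-qr_0}$, and $1-3\epsilon\ge\frac12$. Iterating \eqref{eq:ind} over consecutive stretches gives, with $\Q_n^E$-probability at least $1-\delta$,
\[
\log I_q\ge-qr_0\log2-\frac{bn}t\Big|\log\frac a8\Big|+n\log\sm(q).
\]
Since $a$ does not depend on $t$, the proposition follows by taking $t$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typ}]
Let $\delta'>0$. Choose a compact set $\mathcal K$ with $\min_{\mathcal K}\rho>0$ and $\int_{\mathcal K}\rho\ge1-\delta'$. By Lemma~\ref{lem:apriori}(d), for small $b$ the expected fraction of eigenvalues outside $\mathcal K$ is at most $2\delta'$. Put $L_\alpha(q)=(bn)^{-1}\log I_q(u_\alpha)$.

Cover $\mathcal K$ by finitely many intervals of length $b$. For each fixed $q'>1$, Theorem~\ref{thm:av} and Markov's inequality give
\begin{equation}\label{eq:up}
L_\alpha(q')\le-\kappa(\lambda_\alpha)T(q')+\delta'
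\end{equation}
for all $\lambda_\alpha\in\mathcal K$, apart from an expected fraction that tends to $0$ as $n\to\infty$. For each fixed $q'\in(1,\vartheta)$, integrating Proposition~\ref{prop:lower} against $\rho_n(E)\,dE$ gives
\begin{equation}\label{eq:low}
L_\alpha(q')\ge-\kappa(\lambda_\alpha)T(q')-\delta'
\end{equation}
for all $\lambda_\alpha\in\mathcal K$, apart from an expected fraction of at most $\delta'$. This proves the theorem for $q<\vartheta$.

Let $q\ge\vartheta$. The upper bound follows from $I_q\le I_\vartheta^{q/\vartheta}$ and \eqref{eq:up} with $q'=\vartheta$. For the lower bound take $1<q_1<q_2<\vartheta$. The function $L_\alpha$ is convex, so
\[
L_\alpha(q)\ge L_\alpha(q_2)+\frac{q-q_2}{q_2-q_1}\big(L_\alpha(q_2)-L_\alpha(q_1)\big).
\]
Use \eqref{eq:low} at $q_2$ and \eqref{eq:up} at $q_1$. As $q_1,q_2\uparrow\vartheta$,
\[
T(q_2)+\frac{q-q_2}{q_2-q_1}\big(T(q_2)-T(q_1)\big)\longrightarrow T(\vartheta)+(q-\vartheta)T'(\vartheta)=\tau(q).
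\]
It remains to choose first $q_1$ and $q_2$ close to $\vartheta$, then $\delta'$ small, and finally $b$ small.
\end{proof}

\end{document}
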